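\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nS}{\nabla^{\Sigma}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{The Anisotropic Sessile Drop Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a crystal of prescribed volume resting on a horizontal plane under gravity, with no symmetry assumption on its surface tension. In $\R^3$ we prove that for every smooth elliptic surface tension, every partial wetting coefficient and every volume there is exactly one stable equilibrium of genus zero, up to horizontal translations, and that it is uniformly convex. This extends Finn's uniqueness theorem from liquid drops to crystals, and gives the uniqueness of the energy minimizer for two large classes of surface tensions. In $\R^{n+1}$ with $n\ge3$ we answer the convexity question negatively: there are smooth elliptic surface tensions for which no minimizer is convex.
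\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The shape of a drop resting on a plane under gravity is among the oldest questions in capillarity. For an isotropic surface tension it is well understood. Gonzalez \cite{Go} proved that energy minimizers exist and are rotationally symmetric, and Gonzalez and Tamanini \cite{GT} proved that they are convex. Wente \cite{We} obtained the symmetry of all equilibria, and Finn \cite{Fi} showed that the symmetric drop is determined by its volume and contact angle.

The surface tension of a crystal depends on the normal direction. Without gravity the minimizer is a truncated Wulff shape \cite{Wi}, and Guo and Xia \cite{GX} showed that it is the only stable equilibrium. The problem with gravity was studied in 1983 by Avron, Taylor and Zia \cite{ATZ}, who solved it in the plane and obtained qualitative results in space. Baer \cite{Ba} proved convexity in all dimensions, and uniqueness in the smooth case, for the surface tensions that admit a symmetrization. For these the horizontal sections of the Wulff shape are homothetic. A general surface tension admits neither symmetrization nor reflection, and these works leave both questions open. The related problem of Almgren concerns crystals in a convex potential, with no contact line; see \cite{Mc,FM,DG,LM}.

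Recently, Ding, Gao, Li and Liu \cite{DGLL} studied the anisotropic capillary $L_p$-Minkowski problem. They translate the Wulff shape so that the capillary condition becomes a free boundary condition, parametrize convex hypersurfaces over the translated cap, and turn the Robin condition into a Neumann condition by passing to a quotient. Here we apply this point of view to the sessile crystal.

Let $e=(0,\dots,0,1)$ and $\R^{n+1}_+=\{x_{n+1}>0\}$. We call $\{x_{n+1}=0\}$ the table, and write $x'$ for the horizontal part of $x$. Let $W_0$ be a convex body with the origin in its interior and with support function $F_0$. We say that $W_0$ is \emph{regular} if $F_0$ is smooth and $\nabla^2F_0+F_0I>0$ on $\mathbb S^n$. Given $\omega_0\in(-F_0(e),F_0(-e))$ and $g>0$, the energy of a set $E\subset\R^{n+1}_+$ of finite perimeter is
\begin{equation}\label{energy}
\E(E)=\int_{\partial^*E\cap\R^{n+1}_+}F_0(\nu)+\omega_0|\Omega|+g\int_Ex_{n+1},
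\end{equation}
where $\nu$ is the outer normal and $\Omega$ is the part of $\partial^*E$ on the table. Minimizers are always taken among sets of a given volume.

\medskip
\textbf{Anisotropic Sessile Drop Problem}: For a general surface tension and $n\ge2$, is the equilibrium shape of given volume unique up to horizontal translations, and is it convex?
\medskip

Choose an interior point $p$ of $W_0$ with $p_{n+1}=-\omega_0$. Let $W=W_0-p$ be the translated Wulff shape and $F$ its support function, extended $1$-homogeneously. We write
\[
C=W\cap\{x_{n+1}\ge0\},\qquad D=W\cap\{x_{n+1}=0\}.
\]
Thus $C$ is the minimizer without gravity and $D$ is its base. For regular $W$, let $\xi=DF(\nu)$ be the point of $\partial W$ with normal $\nu$, and let $Z(\nu)=\xi_{n+1}$ be its height.

\begin{definition}
An equilibrium is a bounded open set $E\subset\R^{n+1}_+$ whose free surface $\Sigma=\overline{\partial E\cap\R^{n+1}_+}$ is a smooth embedded hypersurface with nonempty boundary $\partial\Sigma=\Sigma\cap\{x_{n+1}=0\}$, such that
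\begin{equation}\label{EL}
H=\lambda-gx_{n+1}\quad\text{in }\Sigma,\qquad Z(\nu)=0\quad\text{on }\partial\Sigma.
\end{equation}
Here $H$ is the anisotropic mean curvature and $\lambda$ is a constant. It is stable if the second variation of $\E$ is nonnegative for all volume-preserving variations. For $n=2$, its genus is the genus of $\Sigma$.
\end{definition}

Our first theorem treats the physical dimension, for all wetting coefficients.

\begin{theorem}\label{thmA}
Let $n=2$, let $W_0$ be regular, $\omega_0\in(-F_0(e),F_0(-e))$ and $g>0$. For every $V>0$ there is a stable equilibrium of genus zero with volume $V$, and it is unique up to horizontal translations. It is convex, the principal curvatures of $\Sigma$ are positive up to the boundary, and $\lambda$ is a strictly decreasing function of $V$.
\end{theorem}

We say that $C$ has \emph{no overhang} if $C\subset D+[0,\infty)a$ for some vector $a$ with $a_{n+1}=1$. This holds, for instance, if $W_0$ is symmetric about the table and $\omega_0\le0$.

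\begin{theorem}\label{thmB}
In the setting of Theorem \ref{thmA}, minimizers exist and are stable equilibria. Suppose that one of the following holds:
\begin{enumerate}
\item $C$ has no overhang;
\item $W_0$ is symmetric about two distinct vertical planes.
\end{enumerate}
Then for every volume the minimizer is unique up to horizontal translations, and it is the equilibrium of Theorem \ref{thmA}.
\end{theorem}

In every higher dimension convexity fails, even for weak gravity.

\begin{theorem}\label{thmC}
Let $n\ge3$ and $V>0$. For every sufficiently small $g>0$ there are a regular $W_0$ and a coefficient $\omega_0$ such that $C$ has no overhang, minimizers of volume $V$ exist, and none of them is convex.
\end{theorem}

\begin{remark}
We do not prove that minimizers in $\R^3$ always have genus zero. If both conditions of Theorem \ref{thmB} fail, Theorem \ref{thmA} identifies any minimizer of genus zero, but does not exclude one with handles. On the other hand, the convexity of the boundary of the capillary Wulff shape, assumed in \cite{DGLL}, is not needed here.
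\end{remark}

\textbf{Plan of the paper.}
Section \ref{sec2} fixes notation. The proof of Theorem \ref{thmA} is built on the auxiliary function
\[
w=\lambda x_3-\tfrac12gx_3^2-Z(\nu),
\]
which vanishes on $\partial\Sigma$ because of the translation. In Section \ref{sec3} we show that $w$ and the longitude of $\nu$ are global coordinates on a stable equilibrium of genus zero. The nodal domain argument used there is classical; see \cite{AS,CC,Gh,NZ}. In Section \ref{sec4} we rewrite \eqref{EL} as a Monge--Amp\`ere type equation over the Wulff shape and derive a comparison principle for $w$. It gives $w\le Z$, an estimate in the spirit of Payne and Philippin \cite{PP}. Convexity then follows from the sliding method of Berestycki and Nirenberg \cite{BN}, applied in the variable $w$. In Section \ref{sec5} we prove uniqueness by a Minkowski decomposition of the wetted region. We prove existence by the continuity method as in \cite{DGLL}, keeping track of the index as in \cite{DaM}. Theorem \ref{thmB} is proved in Section \ref{sec6}. In Section \ref{sec7} we prove Theorem \ref{thmC} with an explicit polytope and a theorem of Figalli and Zhang \cite{FZ}.

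\section{Preliminary}\label{sec2}
\subsection{The translated Wulff shape}
By the divergence theorem, the integral of $\nu$ over the free surface is $|\Omega|e$. Hence, as in \cite{DM1,DGLL},
\[
\E(E)=\PP(E)+g\int_Ex_{n+1},\qquad \PP(E):=\int_{\partial^*E\cap\R^{n+1}_+}F(\nu).
\]
For the same reason, horizontal translations of $W$ do not change $\E$. Energy and volume are also unchanged if the same shear $x\mapsto x+x_{n+1}a'$ is applied to $E$ and $W$. If $E$ solves \eqref{EL} with $(\lambda,g)$, then $sE$ solves it with $(\lambda/s,g/s^2)$.

Until Section \ref{sec7}, $W$ is regular. Let $\nabla$ be the connection of $\mathbb S^n$ and put
\[
A=\nabla^2F+FI,\qquad \eps=e-\nu_{n+1}\nu .
\]
Then $\nabla Z=A\eps$ and $\nabla\eps=-\nu_{n+1}I$. So $Z$ increases strictly along each meridian, from $-F(-e)<0$ to $F(e)>0$. The set
\[
\A=\{\nu\in\mathbb S^n:Z(\nu)\ge0\}
\]
is therefore a smooth closed ball, $\pm e\notin\partial\A$, and $\eps$ points into $\A$ along $\partial\A$. In particular an equilibrium meets the table transversally.

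\subsection{The second variation}
On $\Sigma$ we write $t=x_{n+1}$ and $S=d\nu$, so that $d\xi=AS$ and $H=\tr(AS)$. Let $\mu$ be the outer unit conormal of $\partial\Sigma$. Set
\[
Lf=\dv(A\nS f)+\big(\tr(AS^2)-g\nu_{n+1}\big)f,\qquad q=-\frac{\nu_{n+1}}{\mu_{n+1}}\<AS\mu,\mu\>.
\]
At an equilibrium, a variation with normal speed $f$ changes $H+gt$ by $-Lf$. Stability means that
\begin{equation}\label{Q}
Q(f):=-\int_\Sigma fLf+\int_{\partial\Sigma}f\big(\<A\nS f,\mu\>-qf\big)\ge0\quad\text{whenever }\int_\Sigma f=0.
\end{equation}
See \cite[Sections 3 and 4]{GX}; gravity only adds the term $g\nu_{n+1}f^2$. After integrating by parts, $Q$ extends to a symmetric bilinear form on $H^1(\Sigma)$. We call $\<A\nS f,\mu\>=qf$ the Robin condition.

\begin{lemma}\label{jacobi}
For a constant vector $v$, the function $\nu_v=\<\nu,v\>$ satisfies $L\nu_v=-gv_{n+1}$. If $v$ is horizontal, it also satisfies the Robin condition.
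\end{lemma}
\begin{proof}
On any hypersurface, $\dv(A\nS\nu_v)+\tr(AS^2)\nu_v=\<\nS H,v\>$; see \cite[Section 4]{GX}. Since $\nS H=-g\eps$, the first claim follows.

On $\partial\Sigma$ we have $\eps=\mu_{n+1}\mu$, and $\nS Z=SA\eps$ is parallel to $\mu$. So $\mu$ is an eigenvector of $SA$. For every function $f$ of the normal this gives
\begin{equation}\label{robin}
\<A\nS f,\mu\>-qf=\frac{\<AS\mu,\mu\>}{\mu_{n+1}}\big(\<\nabla f,\eps\>+\nu_{n+1}f\big).
\end{equation}
For $f=\nu_v$ the last bracket equals $v_{n+1}$.
\end{proof}

\subsection{The support function}
Where $S>0$, we parametrize $\Sigma$ locally by its normal. If $h$ is the support function, the position is $X=\nabla h+h\nu$, and
\[
R:=S^{-1}=\nabla^2h+hI,\qquad t=\<\nabla h,\eps\>+\nu_{n+1}h,\qquad \nabla t=R\eps .
\]
The tensors $\nabla R$ and $\nabla A$ are totally symmetric. We call an equilibrium \emph{admissible} if $S>0$ and $\nu:\Sigma\to\A$ is a diffeomorphism. In that case \eqref{EL} reads
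\begin{equation}\label{hEq}
\tr(AR^{-1})+gt=\lambda\quad\text{in }\A,\qquad t=0\quad\text{on }\partial\A.
\end{equation}
For $g=0$ and $\lambda=n$, the solution $h=F$ corresponds to $C$.

\section{Stable equilibria of genus zero in $\overline{\R^3_+}$}\label{sec3}
In Sections \ref{sec3}--\ref{sec5} we take $n=2$. The first lemma holds for any genus.

\begin{lemma}\label{courant}
Let $E$ be a stable equilibrium and $v\ne0$ horizontal. Then the sets $U^\pm=\{x\in\Sigma:\pm\nu_v>0\}$ are nonempty and connected, and $\Sigma$ is connected.
\end{lemma}
\begin{proof}
On each component of $\Sigma$, the function $\nu_v$ is nonzero where $\<x,v\>$ is maximal, and has integral zero by Stokes' theorem. So each component meets both $U^+$ and $U^-$.

Suppose that $U_1,U_2$ are two components of $U^+$. Choose nonzero $c_1,c_2$ so that $f=\nu_v(c_1\mathbf 1_{U_1}+c_2\mathbf 1_{U_2})$ has mean zero. By Lemma \ref{jacobi}, $Q(f)=0$. Thus $f$ minimizes $Q$ among functions of mean zero, so it is smooth and $Lf$ is constant. Since $f=0$ on $U^-$, the constant is zero, and unique continuation gives $f\equiv0$. This is a contradiction. The same argument applies to $U^-$.
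\end{proof}

\begin{lemma}\label{nocrit}
If in addition $E$ has genus zero, then $\nu_v$ and $d\nu_v$ have no common zero on $\Sigma$, boundary included.
\end{lemma}
\begin{proof}
Fill the boundary circles of $\Sigma$ with discs to obtain a sphere. Suppose that $x$ is a common zero. We use the theorem of Hartman and Wintner \cite{HW}: a $C^2$ function near $0\in\mathbb C$ with $|\Delta y|\le c(|y|+|Dy|)$ either vanishes identically near $0$, or has the form $\mathrm{Re}(az^j)+o(|z|^j)$ with $a\ne0$.

If $x$ is interior, apply this to $\nu_v$ in isothermal coordinates for the metric $A^{-1}$. Then $j\ge2$, so there are four short arcs issuing from $x$, in cyclic order, which lie in $U^+,U^-,U^+,U^-$ apart from $x$.

If $x\in\partial\Sigma$, choose a horizontal $v_1$ with $\nu_{v_1}(x)>0$. By Lemma \ref{jacobi}, the quotient $y=\nu_v/\nu_{v_1}$ solves near $x$ the Neumann problem
\[
\dv(\nu_{v_1}^2A\nS y)=0,\qquad \<A\nS y,\mu\>=0 .
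\]
Take isothermal coordinates on a half-disc. The even reflection of $y$ is $C^2$ and satisfies $|\Delta y|\le c|Dy|$. Hence $y=a\,\mathrm{Re}\,z^j+o(|z|^j)$ with $a$ real and $j\ge2$. Replacing $v$ by $-v$ if necessary, we may assume $a>0$. The rays $\arg z=0,\pi/j,2\pi/j$ give three arcs in $U^+,U^-,U^+$. The boundary circle through $x$ is a closed plane curve, so it contains a point of $U^-$. We join $x$ to that point through the filling disc, and take this as the fourth arc.

In both cases, since $U^+$ is connected, there is a Jordan curve in $U^+\cup\{x\}$ which leaves $x$ along the first arc and returns along the third. It separates the second arc from the fourth. Both of these end in $U^-$, which contradicts the connectedness of $U^-$.
\end{proof}

Write $\nu'=\rho\,\mathbf n(\phi)$, where $\rho=|\nu'|$, $\mathbf n=(\cos\phi,\sin\phi)$ and $\boldsymbol\tau=(-\sin\phi,\cos\phi)$. Recall that $w=\lambda t-\frac12gt^2-Z$. Thus
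\begin{equation}\label{w}
dw=H\,dt-dZ,\qquad H^2=\lambda^2-2g(w+Z),\qquad w=0\ \text{ on }\partial\Sigma.
\end{equation}

\begin{proposition}\label{coord}
Let $E$ be a stable equilibrium of genus zero. Then $\Sigma$ is a disc, and its highest point $o$ is the only point with vertical normal. Moreover $S>0$ at $o$, $H>0$ on $\Sigma$, and
\[
(\phi,w):\Sigma\setminus\{o\}\to\mathbb S^1\times[0,w_0),\qquad w_0=w(o),
\]
is a diffeomorphism.
\end{proposition}
\begin{proof}
Let $J=\nu\times\cdot$ be the rotation of $T\Sigma$ by a right angle. Where $\rho>0$ we have $\eps=\rho J\boldsymbol\tau$ and $\rho\nS\phi=S\boldsymbol\tau$. The last vector is nonzero, by Lemma \ref{nocrit} with $v=\boldsymbol\tau$. Every $2\times2$ matrix satisfies $(\tr B)I-B=JB^TJ^{-1}$. Therefore
\[
\nS w=(H-SA)\eps=\rho^2JA\nS\phi ,
\]
and $d\phi\wedge dw\ne0$ where $\rho>0$.

Where $\rho=0$, all $\nu_v$ with $v$ horizontal vanish, so $\det S\ne0$ by Lemma \ref{nocrit}. At such a point $\nS w=0$, and the Hessian of $w$ is
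\[
-\nu_3(H-SA)S=-\nu_3\det(AS)\,A^{-1},
\]
which is definite.

So every zero of $J\nS w$ has index $+1$, and this field is nonzero and tangent along $\partial\Sigma$. A highest point $o$ is a zero. By the Poincar\'e--Hopf theorem, the number of zeros is $\chi(\Sigma)\le1$. Hence $\Sigma$ is a disc and $o$ is the only zero. At $o$ we have $\nu=e$ and $S\ge0$, so $S>0$ there. Consequently $H\ge H(o)>0$.

The only critical point of $w$ is thus a nondegenerate maximum. It follows that $w>0$ in the interior, and that the level sets $\{w=c\}$ for $0\le c<w_0$ are circles. On each of them $\phi$ is a covering of $\mathbb S^1$. Its degree is $\pm1$, because $\nu$ is a diffeomorphism near $o$.
\end{proof}

\section{The convexity of stable equilibria}\label{sec4}
\subsection{A comparison principle}
In this subsection we consider pieces of surfaces with $S>0$ and $H=\lambda-gt$, where $g\ge0$, parametrized by the normal. We set
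\[
P=HR-A,\qquad \Theta=\frac g{H^2},\qquad \Phi(P)=\frac{\det(P+A)}{\det A}\<P\eps,\eps\>,
\]
and denote the entries of $P^{-1}$ by $P^{jk}$. For $g=0$, the Monge--Amp\`ere equation below expresses Bonnet's relation between surfaces of constant mean curvature and of constant Gauss curvature.

\begin{lemma}\label{MA}
We have $P>0$, $\det P=\det A$, $\nabla w=P\eps$, and
\begin{equation}\label{wEq}
P^{jk}w_{jk}=\<\nabla\log\det A,\eps\>-2\nu_3+\Theta\,\Phi(P).
\end{equation}
\end{lemma}
\begin{proof}
If $\kappa_1,\kappa_2$ are the eigenvalues of $AS$, those of $A^{-1}P$ are $\kappa_2/\kappa_1$ and $\kappa_1/\kappa_2$. This gives the first two claims. The third is \eqref{w}, and differentiating it yields
\begin{equation}\label{hess}
w_{jk}=\eps_i\nabla_kP_{ij}-\nu_3P_{jk}.
\end{equation}
By the symmetry of $\nabla R$ and $\nabla A$,
\[
\nabla_kP_{ij}=\nabla_iP_{jk}+H_kR_{ij}-H_iR_{jk},\qquad \nabla H=-gR\eps .
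\]
Hence
\[
P^{jk}w_{jk}=\<\nabla\log\det P,\eps\>-2\nu_3+g\big\<\big(\tr(P^{-1}R)R-RP^{-1}R\big)\eps,\eps\big\>.
\]
By the Cayley--Hamilton theorem, the matrix in the last term is $\det(P^{-1}R)P$. Since $HR=P+A$, we obtain \eqref{wEq}.
\end{proof}

\begin{lemma}\label{compare}
Consider two such pieces, with possibly different $\lambda$ and $g$, defined near $\nu_0\ne-e$. If $\Theta_1>\Theta_2$ at $\nu_0$, then $w_1-w_2$ has no local maximum at $\nu_0$.
\end{lemma}
\begin{proof}
Put $\delta=w_1-w_2$ and $N=P_1-P_2$, so that $\nabla\delta=N\eps$. The matrix $P_2^{-1}P_1$ has eigenvalues $\sigma$ and $1/\sigma$. So $P_2^{-1}N$, which is self-adjoint for the metric $P_2$, has eigenvalues $\sigma-1$ and $-(\sigma-1)/\sigma$. Their moduli are comparable, and therefore
\begin{equation}\label{key}
|N|\,|\eps|\le c|\nabla\delta|\quad\text{near }\nu_0 .
\end{equation}
By \eqref{wEq},
\[
P_1^{jk}\delta_{jk}=(P_2^{jk}-P_1^{jk})(w_2)_{jk}+(\Theta_1-\Theta_2)\Phi(P_1)+\Theta_2\big(\Phi(P_1)-\Phi(P_2)\big).
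\]
The last term is $O(|N||\eps|^2)$. By \eqref{hess}, the first is $\nu_3(\sigma+\sigma^{-1}-2)+O(|N||\eps|)$. If $\nu_0=e$, then $\nu_3(\sigma+\sigma^{-1}-2)\ge0$ near $\nu_0$. Otherwise $|\eps|$ is bounded below near $\nu_0$, and this term is also $O(|N||\eps|)$. In both cases \eqref{key} gives
\[
P_1^{jk}\delta_{jk}+c|\nabla\delta|\ge(\Theta_1-\Theta_2)\Phi(P_1)\ge0\quad\text{near }\nu_0.
\]
If $\nu_0$ were a local maximum, the strong maximum principle would make $\delta$ locally constant. This is impossible, since $\Phi(P_1)>0$ where $\eps\ne0$.
\end{proof}

\subsection{Estimate of the Gauss image}
In the rest of this section $E$ is a stable equilibrium of genus zero and $g>0$.

\begin{proposition}\label{image}
We have $Z\ge w$ on $\Sigma$. In particular $Z>0$ in the interior.
\end{proposition}
\begin{proof}
Otherwise $w-Z$ has an interior maximum point $x$, where $(H-2SA)\eps=0$. If $x\ne o$, then $H/2$ is an eigenvalue of $SA$, so both eigenvalues equal $H/2>0$. Hence $S>0$ at $x$, whether or not $x=o$. Also $\nu(x)\ne-e$. For the Wulff shape, with $\lambda=2$ and $g=0$, we have $w_2=Z$ and $\Theta_2=0$. This contradicts Lemma \ref{compare}.
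\end{proof}

\subsection{Positivity of the curvature}
We now regard $Z$ as a function of $(\phi,w)$. Let $k(\phi,Z)$ be the support function of the section of $W$ at height $Z$. As $W$ is regular,
\[
r:=k_{\phi\phi}+k>0,\qquad m:=-k_{ZZ}>0 .
\]
Subscripts on $k,r,m$ denote partial derivatives in the variables $(\phi,Z)$.

\begin{lemma}
On $\mathbb S^1\times[0,w_0)$ we have
\begin{equation}\label{ZEq}
rZ_{ww}+mZ_{\phi\phi}+r_Z(Z_w^2-1)+2m_\phi Z_\phi+m_ZZ_\phi^2
+\frac{g\big(r(1+Z_w)^2+mZ_\phi^2\big)}{\lambda^2-2g(w+Z)}=0 .
\end{equation}
The numerator and the denominator of the last term are positive.
\end{lemma}
\begin{proof}
We have $\xi'=k\mathbf n+k_\phi\boldsymbol\tau$, so
\[
d\xi'=k_Z\,dZ\,\mathbf n+\tilde\alpha\,\boldsymbol\tau,\qquad \tilde\alpha=r\,d\phi+k_{\phi Z}\,dZ .
\]
The surfaces $\Sigma$ and $\partial W$ have parallel tangent planes. Hence $dx'=k_Z\,dt\,\mathbf n+\alpha\,\boldsymbol\tau$, where $(\alpha,dt)$ is a coframe on $\Sigma\setminus\{o\}$. The equation $\tr d\xi=H$ reads $\tilde\alpha\wedge dt+\alpha\wedge dZ=H\alpha\wedge dt$. Together with the two components of $d(dx')=0$, this gives
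\begin{equation}\label{forms}
\alpha\wedge dw=\tilde\alpha\wedge dt,\qquad d\phi\wedge\alpha=dk_Z\wedge dt,\qquad d\alpha=-k_Z\,d\phi\wedge dt .
\end{equation}
By \eqref{w},
\begin{equation}\label{tZ}
Ht_w=1+Z_w,\qquad Ht_\phi=Z_\phi,\qquad Z_\phi t_w-Z_wt_\phi=t_\phi .
\end{equation}
The first two equations of \eqref{forms} therefore give
\[
\alpha=(rt_w+k_{\phi Z}t_\phi)\,d\phi+(k_{\phi Z}t_w-mt_\phi)\,dw .
\]
Insert this in the third, and use \eqref{tZ}, $k_{\phi ZZ}=-m_\phi$ and $k_{\phi\phi Z}+k_Z=r_Z$. The result is
\[
rt_{ww}+mt_{\phi\phi}+r_Z(Z_w-1)t_w+2m_\phi t_\phi+m_ZZ_\phi t_\phi=0 .
\]
Differentiating \eqref{tZ} gives $Ht_{ww}=Z_{ww}+gt_w^2$ and $Ht_{\phi\phi}=Z_{\phi\phi}+gt_\phi^2$. Multiplying the previous equation by $H$, we obtain \eqref{ZEq}. Its last term has denominator $H^2$ and numerator $gH^2(rt_w^2+mt_\phi^2)$, and $dt\ne0$ away from $o$.
\end{proof}

\begin{proposition}\label{convex}
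Every stable equilibrium of genus zero is admissible and convex.
\end{proposition}
\begin{proof}
Extend $Z$ continuously by $Z(\phi,w_0)=F(e)$. By Propositions \ref{coord} and \ref{image},
\begin{equation}\label{between}
0=Z(\phi,0)<Z(\phi,w)<Z(\phi,w_0)\quad\text{for }0<w<w_0 .
\end{equation}
Let $c\ge0$ be the largest number such that $Z(\phi,w+c)\le Z(\phi,w)$ for some $(\phi,w)$ with $0\le w\le w_0-c$. Suppose that $c>0$. By \eqref{between}, such a point has $0<w<w_0-c$. By maximality and continuity, $Z(\cdot,\cdot+c)-Z$ is nonnegative nearby, so it has a zero minimum there.

Thus $Z$ has the same value and gradient at $(\phi,w)$ and $(\phi,w+c)$, and $rZ_{ww}+mZ_{\phi\phi}$ is not smaller at the second point. The last term of \eqref{ZEq} is strictly larger at the second point, and the remaining terms agree. This contradiction shows that $c=0$, so $Z_w\ge0$.

On $\{w=0\}$ we have $Z_w\ge1$ by Proposition \ref{image}. Suppose that $Y=Z_w$ vanishes at an interior point. There $DY=0$ and $D^2Y\ge0$. Differentiating \eqref{ZEq} in $w$ gives, at that point,
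\[
rY_{ww}+mY_{\phi\phi}+2g^2H^{-4}(r+mZ_\phi^2)=0,
\]
which is impossible. Hence $Z_w>0$ everywhere.

Since $(\phi,Z)$ are coordinates on $\mathbb S^2\setminus\{\pm e\}$, the Gauss map is a diffeomorphism from $\Sigma$ onto $\A$. So $\det S\ne0$, and $S>0$ because this holds at $o$. Finally $\overline E$ is closed, connected and locally convex, also along the contact line. It is convex by the Tietze--Nakajima theorem.
\end{proof}

\section{Proof of Theorem \ref{thmA} ($n=2$)}\label{sec5}
We begin with uniqueness.

\begin{proposition}\label{unique}
Let $E_1,E_2$ be admissible equilibria for the same $g>0$. If $\lambda_1=\lambda_2$, they are horizontal translates of each other. If $\lambda_1<\lambda_2$, then $|E_1|>|E_2|$.
\end{proposition}
\begin{proof}
Let $\lambda_1\le\lambda_2$; both are positive because $H>0$. The functions $w_1,w_2$ are defined on $\A$ and vanish on $\partial\A$. Where $w_1>w_2$, \eqref{w} gives $\Theta_1>\Theta_2$. By Lemma \ref{compare},
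\begin{equation}\label{order}
w_1\le w_2\quad\text{in }\A .
\end{equation}
If $\lambda_1=\lambda_2$, then $w_1=w_2$ by symmetry. So $H_1=H_2$ by \eqref{w}, and $P_1=P_2$ by \eqref{key}. Hence $R_1=R_2$, and $X_1-X_2$ is a constant horizontal vector.

Next we compute the volume of an admissible equilibrium from boundary data. On $\partial\A$ we have $\nabla w=\beta\nabla Z$, that is, $P\eps=\beta A\eps$, with $\beta>0$. The tangent $\eta$ of $\partial\A$ satisfies $\<A\eps,\eta\>=0$. Since $A^{-1}P$ is $A$-self-adjoint with determinant one, it follows that
\[
P\eta=\beta^{-1}A\eta,\qquad \lambda R\eta=(1+\beta^{-1})A\eta .
\]
Here $R\eta=dX(\eta)$ is tangent to $\partial\Omega$, and $A\eta=d\xi(\eta)$ is tangent to $\partial D$. Let $r_D$ be the radius of curvature of $\partial D$. We conclude that
\begin{equation}\label{mink}
\lambda\Omega=D+G,
\end{equation}
where $G$ is a planar convex body with radius of curvature $r_D/\beta$.

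On $\Sigma$ we have $d(\xi_1dx_2-\xi_2dx_1)=H\,dx_1\wedge dx_2$. By Stokes' theorem,
\[
2V(\Omega,D)=\int_\Sigma H\nu_3=\lambda|\Omega|-g|E|,
\]
where $V(\cdot,\cdot)$ is the mixed area. Multiplying by $\lambda$ and using \eqref{mink}, we obtain
\begin{equation}\label{vol}
g\lambda|E|=|D+G|-2V(D+G,D)=|G|-|D| .
\end{equation}
By \eqref{order}, $\beta_1\le\beta_2$. So $G_2$ is a Minkowski summand of $G_1$, and $|G_1|\ge|G_2|$. Now \eqref{vol} gives $\lambda_1|E_1|\ge\lambda_2|E_2|$, which proves the second claim.
\end{proof}

\begin{lemma}\label{kernel}
On an admissible equilibrium with $g\ge0$, the kernel of $L$ with the Robin condition is spanned by $\nu_1$ and $\nu_2$.
\end{lemma}
\begin{proof}
Regard an element $f$ of the kernel as a function on $\A$, and let a dot denote the derivative at $s=0$ along $h+sf$. By \eqref{robin}, $\dot t=0$ on $\partial\A$. Define $w$ and $P$ along this family using $\lambda-gt$ in place of $H$. Since $Lf=0$, we have $\det P=\det A+O(s^2)$ in $C^1$. Hence the proof of Lemma \ref{MA} gives \eqref{wEq} up to $O(s^2)$.

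It follows that $\tr(P^{-1}\dot P)=0$ and $\nabla\dot w=\dot P\eps$. The eigenvalues of $P^{-1}\dot P$ are opposite, so $|\dot P||\eps|\le c|\nabla\dot w|$. Differentiating \eqref{wEq} and using \eqref{hess}, we get
\[
\big|P^{jk}\dot w_{jk}-2g^2H^{-4}\Phi(P)\,\dot w\big|\le c|\nabla\dot w| .
\]
Since $\dot w=H\dot t$ vanishes on $\partial\A$, the maximum principle gives $\dot w=0$. Then $\dot t=0$ and $\dot P=0$, so $\nabla^2f+fI=0$. Thus $f=\nu_v$ with $v_3=\dot t=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmA}}]
By Propositions \ref{convex} and \ref{unique}, only existence remains. We fix $\lambda=2$ and let $g$ increase from $0$, starting at $h=F$.

\emph{Openness.} By \eqref{robin}, the linearization of \eqref{hEq} at an admissible equilibrium is $-L$ with the Robin condition. It is self-adjoint, so its kernel and cokernel are both spanned by $\nu_1,\nu_2$. For nearby $(\lambda,g)$, the implicit function theorem gives $h\in C^{2,\alpha}(\A)$ and a horizontal $v$, depending smoothly on $(\lambda,g)$, with
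\[
\tr(AR^{-1})+gt-\lambda=\nu_v\quad\text{in }\A,\qquad t=0\quad\text{on }\partial\A.
\]
The corresponding surface is embedded, and $Z=0$ on its boundary. The first variation of $\E-\lambda|\cdot|$ under translation by $v$ is $\int_\Sigma\nu_v^2$, and it must vanish. So $v=0$. By elliptic regularity we obtain an admissible equilibrium.

Using Proposition \ref{unique} to match these local families, we get a maximal continuous family $E_g$, $0\le g<g_*$, modulo horizontal translations. Since $\<\nabla w,\eps\>=\<P\eps,\eps\>\ge0$, we have $w\ge0$. Then \eqref{w} at $\nu=e$ gives $g_*\le2/F(e)$.

\emph{Stability.} The set $C$ is stable \cite{GX}, so $Q$ has at most one negative eigenvalue when $g=0$. The kernel has constant dimension, so the same holds along the family. Fix $g>0$ and let $\psi=-\partial_\lambda h$. Then $L\psi=1$, $\psi$ satisfies the Robin condition, and $\int_\Sigma\psi=-\partial_\lambda|E|\ge0$ by Proposition \ref{unique}. Hence $Q(\psi)\le0$.

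Suppose that $\int_\Sigma f=0$ and $Q(f)<0$. Then $Q\ge0$ on the $Q$-orthogonal complement of $f$, which contains $\psi$. So $Q(\psi)=0$, and the Cauchy--Schwarz inequality gives $Q(\psi,\cdot)=0$. This contradicts $L\psi=1$. Thus every $E_g$ is stable.

\emph{Closedness.} We claim that $|E_g|\to\infty$ as $g\to g_*$. Suppose that the volumes are bounded along a sequence $g_j\to g_*$. These sets are convex by Proposition \ref{convex}. Their heights lie between $F(e)/2$ and $2/g_j$, because $w\ge0$ and $H>0$. By \eqref{mink}, their bases contain a translate of $D/2$. So the volumes are bounded below, and the bases have bounded area and hence bounded diameter. The normals along the contact lines lie in $\partial\A$, so the contact angles stay away from $0$ and $\pi$. Therefore the diameters of the sets $E_{g_j}$ are bounded. After translations, a subsequence converges to a convex body with interior points.

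Moreover $0<S\le2A^{-1}$. So the free surfaces are covered by graphs with uniform $C^2$ bounds, over discs or over half-discs in vertical planes, of a fixed size. These graphs solve a uniformly elliptic equation with a conormal boundary condition. By Schauder estimates the convergence is smooth up to the boundary. The limit is a stable equilibrium of genus zero, and it is admissible by Proposition \ref{convex}. By openness and Proposition \ref{unique}, the family extends beyond $g_*$. This contradiction proves the claim.

The scale-invariant quantity $g|E_g|^{2/3}$ thus takes every positive value. Dilating, we obtain a stable equilibrium of genus zero for any given $g$ and $V$.
\end{proof}

\section{Proof of Theorem \ref{thmB} (minimizers)}\label{sec6}
The next two lemmas hold in every dimension.

\begin{lemma}\label{exist}
Let $W$ be regular. Minimizers exist for every volume $V$. Each minimizer $E$ is bounded, and $\PP(E)\le\PP(E')+c|E\triangle E'|$ whenever $E'\subset\R^{n+1}_+$ differs from $E$ only in a small ball.
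\end{lemma}
\begin{proof}
Let $I(V)$ be the infimum of the energy. After a shear and a horizontal translation, the highest and lowest points of $W$ lie on the vertical axis. Then $F(0,\nu_{n+1})<F(\nu)$ for $\nu'\ne0$. By convexity, $F(\nu'/s,\nu_{n+1})<F(\nu)$ for such $\nu$ and all $s>1$. So the horizontal dilation $E^s=\{(sx',x_{n+1}):x\in E\}$ satisfies
\begin{equation}\label{dilate}
|E^s|=s^n|E|,\qquad \E(E^s)<s^n\E(E).
\end{equation}
In particular $I(V)/V$ is nonincreasing.

Let $E_j$ be a minimizing sequence. By the relative isoperimetric inequality on unit cubes, each $E_j$ has a definite amount of volume in some unit cube. Gravity bounds the height of that cube. After horizontal translations, a subsequence converges locally to a set $E$ of volume $V'\in(0,V]$. Cut $E_j$ along spheres whose radii tend slowly to infinity and whose intersections with $E_j$ have area tending to zero. Lower semicontinuity then gives
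\[
I(V)\ge\E(E)+\frac{V-V'}{V}I(V).
\]
So $\E(E)/V'\le I(V)/V$, and \eqref{dilate} forces $V'=V$. Thus $E$ is a minimizer.

Ordinary dilations show that $I$ is locally Lipschitz. Hence any minimizer $E$ satisfies $\E(E)\le\E(E')+c|E\triangle E'|$ when $|E\triangle E'|$ is small. Take $E'=E\cap B_s$ and put $\vartheta(s)=|E\setminus B_s|$. The isoperimetric inequality gives $\vartheta^{n/(n+1)}\le c(\vartheta-\vartheta')$ for almost all large $s$. So $\vartheta$ vanishes for large $s$, and $E$ is bounded. The last assertion follows, since the potential is bounded near $E$.
\end{proof}

\begin{lemma}\label{subgraph}
If $C\subset D\times[0,\infty)$, every minimizer is a subgraph $\{0<x_{n+1}<u(x')\}$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{sub}
F(p_1+p_2,1)\le F(p_1,1)+F(p_2,-1),\qquad p_1,p_2\in\R^n .
\end{equation}
For $y\in W$, the point $\bar y=(y',\min\{y_{n+1},0\})$ lies in $W$ by hypothesis. Also $\<y,(p_1+p_2,1)\>\le\<y,(p_1,1)\>+\<\bar y,(p_2,-1)\>$. This proves \eqref{sub}.

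Let $u(x')$ be the length of the vertical section of $E$, and let $E^\downarrow$ be the subgraph of $u$. We claim that $\PP(E^\downarrow)\le\PP(E)$. As in the usual proof of Steiner's inequality, approximation and lower semicontinuity reduce this to polyhedra without vertical faces. Over almost every $x'$ with $u>0$, the free faces have normals $(p_i,\pm1)$ with $\sum p_i=-Du$. They contribute $\sum F(p_i,\pm1)\,dx'$ to $\PP(E)$, while $E^\downarrow$ contributes $F(-Du,1)\,dx'$.

If the section reaches the table, the signs add up to $1$, and the claim follows from the subadditivity of $F$. Otherwise they add up to $0$. We then set one downward face aside, apply subadditivity to the others, and use \eqref{sub}.

Finally $E^\downarrow$ has the same volume as $E$, and strictly smaller gravitational energy unless $E=E^\downarrow$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmB}}]
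We use the regularity theory of De Philippis and Maggi \cite{DM1,DM2}, together with the interior theory of \cite{SSA}. It states that if $W$ is regular and $E\subset\R^3_+$ satisfies the inequality of Lemma \ref{exist}, then the whole free surface is a $C^{1,\alpha}$ surface whose boundary is its intersection with the table, and Young's law $Z(\nu)=0$ holds there.

For a minimizer, $\partial\Sigma\ne\emptyset$, since otherwise we could lower $E$. By Schauder theory $\Sigma$ is smooth. So $E$ is a stable equilibrium, and $\Sigma$ is connected by Lemma \ref{courant}. By Theorem \ref{thmA}, it remains to show that $\Sigma$ has genus zero.

(1) After a shear, Lemma \ref{subgraph} applies, so $\nu_3\ge0$. Since $L\nu_3=-g$, the function $\nu_3$ has no interior zero. Hence the interior of $\Sigma$ projects homeomorphically onto a planar domain.

(2) Let $v$ be the unit normal of one mirror plane. Take the plane $\Pi\perp v$ that bisects the volume of $E$, and reflect either half to get sets $E^\pm$. Then $\E(E^+)+\E(E^-)\le2\E(E)$, so both are minimizers. The connected free surfaces of $E$ and $E^+$ agree on an open set, and hence solve the same elliptic equation. By unique continuation they coincide. Thus $E$ is symmetric about $\Pi$, and $\nu_v=0$ on $\Sigma\cap\Pi$.

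By Lemma \ref{courant}, $U^+$ lies on one side of $\Pi$ and $U^-$ on the other. The point where $\<x,v\>$ is maximal shows that $U^+$ is on the side towards which $v$ points. By the strong maximum principle, all interior zeros of $\nu_v$ lie on $\Pi$. At such a zero, $v$ is an eigenvector of $S$ by symmetry, and $\<Sv,v\>>0$ by Hopf's lemma.

At a point with vertical normal this applies to both mirrors, so $S>0$ there. Hence all critical points of $t$ are nondegenerate extrema. The Poincar\'e--Hopf theorem for $J\nS t$ gives $\chi(\Sigma)\ge1$, so $\Sigma$ is a disc.
\end{proof}

\section{Proof of Theorem \ref{thmC} ($n\ge3$)}\label{sec7}
For a regular Wulff shape, Young's law forces a convex minimizer to have certain support points on the table. We construct a polytope for which gravity lifts such a point off the table, and then approximate.

\begin{lemma}\label{young}
Let $W$ be regular with $C\subset D\times[0,\infty)$, and let $E$ be a convex minimizer. If $Z(\nu_0)<0$ and $\nu_0'\ne0$, then $\<\cdot,\nu_0\>$ attains its maximum over $\overline E$ on the table.
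\end{lemma}
\begin{proof}
By Lemma \ref{subgraph}, $E\subset\overline\Omega\times[0,\infty)$, and $\Omega$ has interior points. Let $x$ maximize $\<\cdot,\nu_0\>$ on $\overline\Omega$, and let $T$ be the tangent cone of $\overline E$ at $x$. Then $\<\cdot,\nu_0'\>\le0$ on $T$.

Along vector fields $Y$ tangent to the table, the first variation of $\PP$ at $E$ is $\int(\lambda-gt)\<Y,\nu\>$. This term scales to zero under blow-up, and normals of convex sets converge almost everywhere. So $T$ is stationary for $\PP$. Its free surface is locally a Lipschitz graph solving a uniformly elliptic Euler--Lagrange equation, and is smooth by De Giorgi's theorem. Since $\tr(AS)=0$ and $S\ge0$, it is flat.

Thus the free surface of $T$ consists of disjoint half-hyperplanes through the origin. Two of them would share their edge, and the base of $T$ would have no interior. Hence $T=\{y:y_{n+1}\ge0,\ \<y,\nu_x\>\le0\}$ for some $\nu_x$, and stationarity gives $Z(\nu_x)=0$. We may scale $\nu_x$ so that $\nu_x'=\nu_0'$. The $0$-homogeneous function $Z=\partial_{n+1}F$ is nondecreasing in the last variable, so $\nu_0=\nu_x-se$ with $s>0$. Therefore $\<y-x,\nu_0\>\le0$ for all $y\in E$.
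\end{proof}

We use the volume-preserving coordinates $z=x_{n+1}$, $y_2=x_2-z$, and $y_i=x_i$ for the other $i\le n$. Given parameters $a,b,c,d$, put
\[
\sigma=y_1+\dots+y_{n-1},\qquad u=\frac z2+\sigma-b,\qquad \ell=z+u+y_2+\dots+y_n,
\]
and
\[
K(a,b,c,d)=\{z,y_1,\dots,y_n\ge0,\ \ z+\sigma\le a,\ \ u\ge0,\ \ y_n\le d,\ \ \ell\ge c\}.
\]
Note that
\begin{equation}\label{relation}
\ell+y_1=\frac z2+2u+y_n+b .
\end{equation}
Let $a_0=2n+2$ and $C=K(a_0,1,1,2)$. Each of the $n+5$ inequalities defines a facet of $C$. The vertical direction is $\partial_z-\partial_{y_2}$, and moving downwards preserves all inequalities except $z\ge0$. So $C\subset D\times[0,\infty)$, where $D$ is the base of $C$.

Choose $p$ in the relative interior of $D$, and $\eta>0$ so small that $p-\eta e$ satisfies all inequalities except $z\ge0$. Let $W=\conv(C\cup\{p-\eta e\})$, with $p$ taken as the origin for $W$. Then $W\cap\{z\ge0\}=C$. Let $\E$ be the corresponding energy, and define $\nu_0$ by
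\[
\<x,\nu_0\>=-\big(\tfrac54z+2\sigma+y_n\big)=-\psi-2b,\qquad \psi:=\frac z4+2u+y_n .
\]
On $C$ we have $\psi\ge z/4$. Also $\psi=0$ at the point of $C$ where $y_2=1$ and the other coordinates vanish; here we use $n\ge3$. So every maximizer of $\<\cdot,\nu_0\>$ over $C$ lies on the table.

\begin{lemma}\label{lift}
Let $g>0$ be small and let $E$ be a convex minimizer of $\E$ with $|E|=|C|$. Then no maximizer of $\<\cdot,\nu_0\>$ over $\overline E$ lies on the table.
\end{lemma}
\begin{proof}
\textbf{Step I: $E$ is a polytope.}
Let $h_C$ be the support function of $C$, and put $\mathcal F(E)=\int_{\partial E}h_C(\nu)$. Since $h_C\le F$ and $h_C(-e)=0$, we have $\mathcal F\le\PP$, with equality on the sets $K(a,b,c,d)$. Hence
\[
\mathcal F(E)+g\int_Ez\le\mathcal F(C)+g\int_Cz .
\]
By Wulff's inequality, its equality case and Blaschke's selection theorem, $E\to C$ as $g\to0$, after horizontal translations.

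We use the following theorem of Figalli and Zhang \cite{FZ}. There is $\gamma>0$ such that, if $|E|=|C|$ and $|E\triangle C|$ is small, some polytope $K$ obtained by translating the facet hyperplanes of $C$ satisfies
\[
|K|=|C|,\qquad \mathcal F(E)-\mathcal F(K)\ge\gamma|E\triangle K| .
\]
Since $\mathcal F(K)\ge\mathcal F(C)$, we get $|E\triangle K|=O(g)$, so $K\to C$. Let $s$ be the height of the base of $K$. As $E$ lies above the table, $s\ge-c_1|E\triangle K|$. The set $K-se$ is a horizontal translate of some $K(a,b,c,d)$, and
\[
\E(K-se)\le\E(E)-(\gamma-c_2g)|E\triangle K|,
\]
with $c_1,c_2$ independent of $g$. So $\overline E=K$ for small $g$, and $s=0$ by minimality. We may thus assume $\overline E=K(a,b,c,d)$, with parameters close to $(a_0,1,1,2)$.

\textbf{Step II: $c>b$.}
If $c\le b$, the set $K(a,b,c,d)$ is a prism over a truncated simplex, with the simplex $\{z,u,y_2,\dots,y_n\ge0,\ \ell<c\}$ removed. Its volume and its moment $\int z$ are
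\[
\mathcal V=\frac{d(a^n-2b^n)}{n!}-\frac{c^{n+1}}{(n+1)!},\qquad
\mathcal M=\frac{d(a^{n+1}-4b^{n+1})}{(n+1)!}-\frac{c^{n+2}}{(n+2)!}.
\]
The support numbers are linear in the parameters, and facet areas are the derivatives of the volume with respect to them. Therefore
\[
\mathcal F=(a_0\partial_a+\partial_b+\partial_c+2\partial_d)\mathcal V .
\]

For $c>b$ the removed simplex protrudes through $\{y_1=0\}$. By \eqref{relation}, the four independent coordinates $z,u,y_1,y_n$ are $O(c-b)$ on the protruding part, which is convex. So its volume and surface area are $O((c-b)^3)$, and the three formulas hold up to an error of that size. In particular they give the correct first derivatives at $c=b$.

Suppose now that $c\le b$. Then $\mathcal F+g\mathcal M-\lambda\mathcal V$ is stationary for some $\lambda$. Its derivatives in $a,b,c,d$ give
\begin{align}
(n-1)\frac{a_0}a&=\lambda'-\frac{ga}n, &\frac{n-1}b&=\lambda'-\frac{2gb}n,\label{ab}\\
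\frac nc&=\lambda-\frac{gc}{n+1}, & n\,\frac{a_0a^{n-1}-2b^{n-1}}{a^n-2b^n}&=\lambda-g\bar z,\label{cd}
\end{align}
where
\[
\lambda'=\lambda-\frac2d,\qquad \bar z=\frac{a^{n+1}-4b^{n+1}}{(n+1)(a^n-2b^n)}\ge\frac a{n+1}>b .
\]
Inserting \eqref{ab} in the second equation of \eqref{cd}, we find $n\lambda'=(n-1)\lambda+2g\bar z$. Consequently
\[
\frac nb=\lambda+\frac{2g(\bar z-b)}{n-1}>\lambda>\frac nc ,
\]
which contradicts $c\le b$.

\textbf{Step III.} By \eqref{relation}, $\psi\ge c-b$ on the base of $\overline E$. The point with $z=2(c-b)$, $y_2=2b-c$ and all other $y_i=0$ has $u=0$ and $\ell=c$, so it lies in $\overline E$. There $\psi=(c-b)/2<c-b$. This proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmC}}]
By scaling we may take $V=|C|$. Fix $g$ as in Lemma \ref{lift}. For $\delta>0$ let $W^\delta=\conv(W\cup(1+\delta)D)$, where the dilation is centered at $p$. If $\nu$ is horizontal or $\nu=\nu_0$, no point of $W^\delta$ above the table maximizes $\<\cdot,\nu\>$. Approximate $W^\delta$ by regular bodies, lower these slightly, and let $\delta\to0$. Since limits of support points are support points, we obtain regular bodies $W_j\to W$ with
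\[
Z_j(\nu_0)<0,\qquad Z_j(\nu)<0\quad\text{for all horizontal }\nu .
\]
For horizontal $\nu$, the support function in direction $\nu$ of the section of $W_j$ at height $s$ is concave in $s$, and is maximal at $s=Z_j(\nu)<0$. Hence $C_j\subset D_j\times[0,\infty)$.

Take $W_j$ as the Wulff shape, with $\omega_0=0$. Minimizers exist by Lemma \ref{exist}. Suppose that for infinitely many $j$ there is a convex minimizer $E_j$. The surface tensions converge uniformly, so $E_j$ is a minimizing sequence for $\E$. These convex sets have fixed volume and bounded area, so they have bounded diameter. After horizontal translations, a subsequence converges to a convex minimizer $E$ of $\E$.

By Lemma \ref{young}, each $\overline{E_j}$ has a maximizer of $\<\cdot,\nu_0\>$ on the table. The same is then true of $\overline E$, contrary to Lemma \ref{lift}. So for all large $j$ no minimizer is convex.
\end{proof}

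\begin{thebibliography}{99}
\bibitem{AS} A. Ainouz and R. Souam, Stable capillary hypersurfaces in a half-space or a slab. \textit{Indiana Univ. Math. J.}, \textbf{65} (2016), 813--831.
\bibitem{ATZ} J. E. Avron, J. E. Taylor and R. K. P. Zia, Equilibrium shapes of crystals in a gravitational field: crystals on a table. \textit{J. Statist. Phys.}, \textbf{33} (1983), 493--522.
\bibitem{Ba} E. Baer, Minimizers of anisotropic surface tensions under gravity: higher dimensions via symmetrization. \textit{Arch. Ration. Mech. Anal.}, \textbf{215} (2015), 531--578.
\bibitem{BN} H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method. \textit{Bol. Soc. Brasil. Mat.}, \textbf{22} (1991), 1--37.
\bibitem{CC} X. Cabr\'e and S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains. \textit{Selecta Math.}, \textbf{4} (1998), 1--10.
\bibitem{DaM} B. Daniel and P. Mira, Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$. \textit{J. Reine Angew. Math.}, \textbf{685} (2013), 1--32.
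\bibitem{DG} G. De Philippis and M. Goldman, A two-point function approach to connectedness of drops in convex potentials. arXiv:1809.01513.
\bibitem{DM1} G. De Philippis and F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law. \textit{Arch. Ration. Mech. Anal.}, \textbf{216} (2015), 473--568.
\bibitem{DM2} G. De Philippis and F. Maggi, Dimensional estimates for singular sets in geometric variational problems with free boundaries. \textit{J. Reine Angew. Math.}, \textbf{725} (2017), 217--234.
\bibitem{DGLL} S. Ding, J. Gao, G. Li and M. Liu, The anisotropic capillary $L_p$-Minkowski problem. arXiv:2603.01066.
\bibitem{FM} A. Figalli and F. Maggi, On the shape of liquid drops and crystals in the small mass regime. \textit{Arch. Ration. Mech. Anal.}, \textbf{201} (2011), 143--207.
\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, Strong stability for the Wulff inequality with a crystalline norm. \textit{Comm. Pure Appl. Math.}, \textbf{75} (2022), 422--446. arXiv:1910.09515.
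\bibitem{Fi} R. Finn, The sessile liquid drop. I. Symmetric case. \textit{Pacific J. Math.}, \textbf{88} (1980), 541--587.
\bibitem{Gh} M. Ghomi, Shadows and convexity of surfaces. \textit{Ann. of Math.}, \textbf{155} (2002), 281--293.
\bibitem{Go} E. Gonzalez, Sul problema della goccia appoggiata. \textit{Rend. Sem. Mat. Univ. Padova}, \textbf{55} (1976), 289--302.
\bibitem{GT} E. Gonzalez and I. Tamanini, Convessit\`a della goccia appoggiata. \textit{Rend. Sem. Mat. Univ. Padova}, \textbf{58} (1977), 35--43.
\bibitem{GX} J. Guo and C. Xia, Stable anisotropic capillary hypersurfaces in a half-space. arXiv:2301.03020.
\bibitem{HW} P. Hartman and A. Wintner, On the local behavior of solutions of non-parabolic partial differential equations. \textit{Amer. J. Math.}, \textbf{75} (1953), 449--476.
\bibitem{Mc} R. J. McCann, Equilibrium shapes for planar crystals in an external field. \textit{Comm. Math. Phys.}, \textbf{195} (1998), 699--723.
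\bibitem{NZ} K. Naff and J. J. Zhu, Free boundary and capillary minimal surfaces in spherical caps I: Low genus. arXiv:2512.12877.
\bibitem{PP} L. E. Payne and G. A. Philippin, Some maximum principles for nonlinear elliptic equations in divergence form with applications to capillary surfaces and to surfaces of constant mean curvature. \textit{Nonlinear Anal.}, \textbf{3} (1979), 193--211.
\bibitem{SSA} R. Schoen, L. Simon and F. J. Almgren, Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals. \textit{Acta Math.}, \textbf{139} (1977), 217--265.
\bibitem{We} H. C. Wente, The symmetry of sessile and pendent drops. \textit{Pacific J. Math.}, \textbf{88} (1980), 387--397.
\bibitem{Wi} W. L. Winterbottom, Equilibrium shape of a small particle in contact with a foreign substrate. \textit{Acta Metall.}, \textbf{15} (1967), 303--310.
\bibitem{LM} Uniqueness and convexity of liquid drops in the large mass regime. Preprint, arXiv:2612.16779.
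\end{thebibliography}
\end{document}
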